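\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\PV}{\operatorname{p.v.}}

\begin{document}

\title{Partial regularity for the fractional mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study level set solutions of the fractional mean curvature flow in $\R^n$, for all $n\geq2$ and $s\in(0,1)$. This flow forms singularities already in the plane, and it has no known analogue of Huisken's monotonicity formula. To our knowledge, no partial regularity theorem was available for it.

We prove that, for almost every level set and almost every time, the moving surface is a $C^{1,\beta}$ hypersurface outside a closed set of dimension at most $n-1-\alpha$, with $\alpha=\alpha(n,s)>0$. For mean convex initial sets no genericity is needed, and the singular points are exactly those where the arrival time satisfies
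$$\Gamma(x_0+x)=\Gamma(x_0)+O(|x|^{1+\alpha}).$$
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with sets $E_t\subset\R^n$, $n\ge2$, whose boundary moves with inner normal velocity equal to the fractional mean curvature
\begin{equation}\label{eq:H}
H[E](x)=\lim_{\delta\to0}\int_{|z|>\delta}\big(1-2\chi_E(x+z)\big)K(z)\,dz,\qquad K(z)=|z|^{-n-s},
\end{equation}
where $s\in(0,1)$. The motion is continued past its singularities by taking the superlevel sets of the viscosity solution of
\begin{equation}\label{eq:flow}
\left\{\begin{array}{rcll}
u_t+|\nabla u|\,H\big[\{u(\cdot,t)\geq u(x,t)\}\big](x)&=&0&\text{in }\R^n\times(0,\infty),\\
u(\cdot,0)&=&u_0&\text{in }\R^n.
\end{array}\right.
\end{equation}
The question we address is how regular these weak solutions are.

The flow is the gradient flow of the fractional perimeter. It appears in the dynamics of dislocations \cite{Imb09}, and as the limit of threshold dynamics with heavy-tailed kernels \cite{CS10}.

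\subsection{The stationary case}
Minimizers of the fractional perimeter were introduced by Caffarelli, Roquejoffre and Savin \cite{CRS10}. They proved an improvement of flatness theorem and a monotonicity formula, which together allow one to run Federer's dimension reduction. Combined with \cite{SV13,BFV14}, this shows that minimizers are smooth outside a closed set of dimension at most $n-3$. Perimeter and flatness estimates for stable sets were obtained in \cite{CSV19}.

\subsection{The parabolic case}
Existence, uniqueness and comparison for \eqref{eq:flow} are due to Imbert \cite{Imb09}; see also \cite{CMP15}. Smooth solutions exist for a short time \cite{JL20}. Convexity and mean convexity are preserved \cite{CNR17,SV19,CN22}. On the other hand, necks can pinch even when $n=2$ \cite{CSV18}, and level sets can fatten \cite{CDNV19}.

The closest regularity result for weak solutions that we know is due to Cameron \cite{Cam19}: a set at bounded distance from a Lipschitz subgraph becomes a Lipschitz subgraph after a finite time. The hypothesis is global, and the result does not bound the singular set of a general flow.

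For the classical mean curvature flow, almost every level set is a Brakke flow of unit density \cite{ES95}. Brakke's theorem \cite{Bra78} then gives regularity outside an $\mathcal H^{n-1}$-null set at almost every time. In the mean convex case the singular set is smaller \cite{Whi00}, and the arrival time is differentiable \cite{CM16}. These results use varifolds or monotonicity formulas such as Huisken's \cite{Hui90}, and no counterpart of these tools is known for \eqref{eq:flow}.

\subsection{Main results}
Set $\sigma=1+s$, $Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^\sigma,t_0]$ and $Q_r=Q_r(0,0)$. We say that $g(x',t)$ is $C^{1,\beta}$ if
\begin{equation}\label{eq:C1b}
|g(y',\tau)-g(x',t)-\nabla g(x',t)\cdot(y'-x')|\le C\big(|y'-x'|+|t-\tau|^{1/\sigma}\big)^{1+\beta}
\end{equation}
for $\tau\le t$. We begin with a local regularity theorem for flat flows.

\begin{thm}\label{thm:flat}
For every $\beta\in(0,s)$ there is $\eps_0>0$, depending only on $n$, $s$ and $\beta$, with the following property. Let $u$ solve the equation in \eqref{eq:flow} for $t>-1$, with $|\{u=0\}|=0$. Assume that
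$$u<0\ \text{ in }Q_1\cap\{x_n>\eps_0\},\qquad u>0\ \text{ in }Q_1\cap\{x_n<-\eps_0\}.$$
Then $\{u=0\}\cap Q_{1/2}$ is a graph $\{x_n=g(x',t)\}$, and $g$ satisfies \eqref{eq:C1b} with $C=C(n,s,\beta)$.
\end{thm}

Here $|\cdot|$ is Lebesgue measure in space-time. The condition $|\{u=\lambda\}|=0$ holds for all but countably many $\lambda$.

A point of $\{u=\lambda\}$ with $t>0$ is \emph{regular} if, in a neighbourhood of it and after a rotation in space, $\{u=\lambda\}$ is a $C^{1,\beta}$ graph for some $\beta>0$, with $u-\lambda$ of opposite signs on its two sides. Otherwise it is \emph{singular}. We write $\Sigma^\lambda$ for the set of singular points, which is closed in $\{t>0\}$, and $\Sigma^\lambda_t$ for its time slices. If $|\{u=\lambda\}|=0$, Theorem \ref{thm:flat} shows that the graph is $C^{1,\beta}$ for all $\beta<s$ near each regular point.

The central result is that $u$ is superlinearly flat at \emph{every} singular point.

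\begin{thm}\label{thm:decay}
There is $\alpha=\alpha(n,s)\in(0,s]$ with the following property. Let $u$ be a solution of \eqref{eq:flow} which is Lipschitz in $(x,t)$, and let $|\{u=\lambda\}|=0$. If $(x_0,t_0)\in\Sigma^\lambda$, then
\begin{equation}\label{eq:decay}
|u(x_0+x,t_0+t)-\lambda|\le C\big(|x|^{1+\alpha}+|t|\big).
\end{equation}
The constant $C$ depends only on $n$, $s$, the Lipschitz constant of $u$, and a lower bound for $t_0$.
\end{thm}

From it we obtain partial regularity. Below, $\dim_{\rm par}$ is the Hausdorff dimension for the metric $|x|+|t|^{1/\sigma}$. In this metric a smoothly moving hypersurface has dimension $n+s$.

\begin{thm}\label{thm:size}
Let $u_0\in C^2_c(\R^n)$, and let $u$ be the solution of \eqref{eq:flow}. Then, for almost every $\lambda$,
$$\dim_{\rm par}\Sigma^\lambda\le n+s-\alpha,\qquad \dim_{\mathcal H}\Sigma^\lambda_t\le n-1-\alpha\quad\text{for almost every }t>0.$$
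\end{thm}

Taking $u_0$ equal to a constant plus the signed distance near a smooth closed hypersurface, we see that the theorem applies to almost all of its nearby parallel hypersurfaces. For mean convex sets no perturbation is needed.

\begin{cor}\label{cor:mc}
Let $E_0$ be a smooth compact set with $H[E_0]>0$ on $\p E_0$. Its flow is $E_t=\{\Gamma\geq t\}$ for a Lipschitz function $\Gamma$. Let $\Sigma_t\subset\{\Gamma=t\}$ be the singular set at time $t>0$. Then:
\begin{itemize}
\item A point $x_0\in\{\Gamma=t\}$ belongs to $\Sigma_t$ if and only if $\Gamma(x_0+x)=\Gamma(x_0)+O(|x|^{1+\alpha})$.
\item $\dim_{\mathcal H}\Sigma_t\le n-1-\alpha$ for almost every $t>0$.
\end{itemize}
\end{cor}

The strategy comes from the work of Ros-Oton and Torres-Latorre \cite{RT24} on the supercritical parabolic obstacle problem. They regard the whole family of free boundaries as a single Lipschitz graph. Then they use comparison arguments, and the gap between the orders of $\p_t$ and of the diffusion, to gain a H\"older exponent at all points at once, with no monotonicity formula. Singular points become critical points of the graph, and a Sard-type lemma from \cite{FRS20} gives the dimension $n-1-\alpha$.

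Here the graph is that of $u$, or of $\Gamma$, and the gap has the opposite sign, since $H$ has order $1+s>1$. Thus the Lipschitz bound in time survives a zoom with homogeneity $1+\alpha\le 1+s$, and it bounds the velocity at contact points. We lower the spatial Lipschitz constant by touching an incremental quotient with a bump and letting the nonlocal term produce a gain, as in \cite[Lemmas 3.3 and 4.2]{RT24}, which in turn build on \cite{CRS17}.

The main difficulty is that the level sets are arbitrary closed sets, with no bound on their perimeter or curvature, and the error created by the bump must be controlled nevertheless. We do so by moving one level set with a diffeomorphism that is a similarity to first order at the contact point (Lemma \ref{lem:move}).

Other ideas are borrowed as well. Displacements of variable length go back to Caffarelli \cite{Caf87}, and the comparison of a set with its translates is used to detect flatness in \cite{SV13,CSV19}. The compactness scheme behind Theorem \ref{thm:flat} is that of \cite{CRS10}. Barriers driven by an ODE in time are from Silvestre \cite{Sil11}. Superlinear separation of leaves near singular points is the mechanism of \cite{CMS24} for area-minimizing hypersurfaces.

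\begin{obs}
The bound on $\Sigma_t^\lambda$ cannot hold at all times, since a slab collapses onto a hyperplane in finite time. Shrinking balls show that \eqref{eq:decay} fails for $\alpha>s$. Our $\alpha$ is obtained by compactness, and we do not claim that it is sharp. We also do not address regularity beyond $C^{1,\beta}$, $\beta<s$, at regular points.
\end{obs}

\subsection{Plan of the paper}
Section \ref{sec:prelim} collects the facts on viscosity solutions that we use. Theorem \ref{thm:flat} is proved in Section \ref{sec:flat}, and Theorem \ref{thm:decay} in Section \ref{sec:decay}. Section \ref{sec:size} contains the proofs of Theorem \ref{thm:size} and Corollary \ref{cor:mc}. Two technical lemmas are left to Appendix \ref{sec:app}.

\section{Preliminaries and Lipschitz bounds}\label{sec:prelim}

We write $F_t$ for the time slices of a set $F\subset\R^n\times\R$. Given a solution $u$, we set
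$$F=\{u\geq0\},\qquad G=\{u\le0\},\qquad M=F\cap G.$$
If a closed set $A$ has an exterior tangent ball at $x\in\p A$, comparison with the tangent half-space shows that the limit $H[A](x)$ exists in $(-\infty,+\infty]$. We denote by $c_0$ the curvature of the unit ball.

\subsection{Basic tools}
Solutions are bounded, uniformly continuous viscosity solutions in the sense of \cite{Imb09}. We use the following standard facts from \cite{Imb09,CMP15}.

Problem \eqref{eq:flow} has a unique solution for bounded Lipschitz data, and the comparison principle holds. The equation is invariant under rigid motions, under $u\mapsto u(rx,r^\sigma t)$, and under $u\mapsto cu+c'$ with $c,c'\in\R$. The set $\{u\ge\lambda\}$ depends only on its initial slice, in a monotone way, and its characteristic function is a subsolution.

Consequently, every set $Z$ of the form $\{u\ge\lambda\}$ or $\{u\le\lambda\}$ has the next two properties.

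\begin{itemize}
\item[(V1)] Let $(x,t)\in Z$, with $t$ larger than the initial time. Let $\phi$ be $C^2$ in space and $C^1$ in time near $(x,t)$, with $\phi(x,t)=0$, $\nabla\phi(x,t)\neq0$, and $\phi\geq0$ on $Z\cap Q_r(x,t)$ for some $r>0$. Then
$$\phi_t(x,t)+|\nabla\phi(x,t)|\,H[Z_t](x)\le0.$$
\item[(V2)] If $B_r(x_0)\cap Z_{t_0}=\emptyset$, then $B_{r(t)}(x_0)\cap Z_t=\emptyset$ for $t\ge t_0$, as long as $r(t)^\sigma=r^\sigma-\sigma c_0(t-t_0)$ is positive.
\end{itemize}

Property (V1) is the subsolution inequality for $\chi_Z$ with test function $1+\phi$. One uses the form of the definition in which the test function replaces the solution only in $B_\delta(x)$, and lets $\delta\to0$. Property (V2) is the comparison with shrinking balls. It implies that each point of $Z$ after the initial time is a limit of points of $Z$ at earlier times. Hence $Z$ cannot cross a continuously moving barrier without first touching it.

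\subsection{Lipschitz bounds}

\begin{prop}\label{prop:lip}
If $u_0\in C^2_c(\R^n)$, the solution of \eqref{eq:flow} is Lipschitz in $\R^n\times[0,\infty)$.
\end{prop}

\begin{proof}
At a point where $\nabla u_0\neq0$, the superlevel set of $u_0$ has interior and exterior tangent balls of radius $|\nabla u_0|/\|D^2u_0\|_{L^\infty}$. Thus $|\nabla u_0||H|\le C|\nabla u_0|^{1-s}\le C$ there. It follows that $u_0-Ct\le u\le u_0+Ct$. Now compare $u$ with its translates in space and in time.
\end{proof}

The next fact is known in essence (see \cite{CN22}), and we include its short proof.

\begin{prop}\label{prop:arrival}
Let $E_0$ be as in Corollary \ref{cor:mc}. There is a compactly supported Lipschitz function $\Gamma\geq0$ such that $E_t=\{\Gamma\ge t\}$ for $t>0$, and $(\Gamma-t)_+$ is a solution of \eqref{eq:flow}.
\end{prop}

\begin{proof}
Let $\mathsf d$ be the signed distance to $\p E_0$, positive inside. Choose $c,\tau>0$ such that $\{\mathsf d\ge a\}$ is smooth with $H\ge2c$ for $|a|\le c\tau$. For small $\eta>0$ we have $E_t\subset\{\mathsf d>ct-\eta\}$ for $t\le\tau$. Indeed, at a first contact point the inclusion would give $H[E_t]\ge2c$, while (V1) would give $H[E_t]\le c$.

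Hence $E_t+z\subset E_0$ for $|z|\le ct\le c\tau$. By comparison, $E_{t'+t}+z\subset E_{t'}$ for all $t'\geq0$. So $\Gamma(x)=\sup\{t:x\in E_t\}$, extended by zero, is $c^{-1}$-Lipschitz, and $E_t=\{\Gamma\geq t\}$. The solution $u\ge0$ with initial datum $\Gamma$ satisfies $\{u(\cdot,t)\ge\lambda\}=E_{t+\lambda}$ for all $\lambda>0$. Therefore $u=(\Gamma-t)_+$.
\end{proof}

\section{$C^{1,\beta}$ regularity of flat flows}\label{sec:flat}

Theorem \ref{thm:flat} follows from an improvement of flatness. No Harnack inequality is needed in its proof. Instead, we trap the interface near the solution of a linear equation whose source is computed from the interface itself.

\begin{prop}\label{prop:improve}
Let $\beta\in(0,s)$. There is $k_0$ such that the following holds for all $k\ge k_0$. Let $u$ be a solution for $t>-1$, with $|M|=0$ and $(0,0)\in M$. Assume that for $j=0,\dots,k$ there is a unit vector $\nu_j$ with
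\begin{equation}\label{eq:flatj}
F\cap Q_{2^{-j}}\subset\{x\cdot\nu_j\le2^{-j(1+\beta)}\},\qquad G\cap Q_{2^{-j}}\subset\{x\cdot\nu_j\ge-2^{-j(1+\beta)}\}.
\end{equation}
Then \eqref{eq:flatj} holds for $j=k+1$, with some unit vector $\nu_{k+1}$.
\end{prop}

\begin{proof}
Suppose that the statement fails for a sequence of solutions with $k\to\infty$. Since $F\cup G$ is the whole space, \eqref{eq:flatj} gives
\begin{equation}\label{eq:nu}
|\nu_j-\nu_{j+1}|\le C2^{-j\beta}.
\end{equation}
Rescale $Q_{2^{-k}}$ to $Q_1$, rotate so that $\nu_k=e_n$, and put $a=2^{-k\beta}$. Then, for $1\le R\le2^k$,
\begin{equation}\label{eq:growth}
F\cap Q_R\subset\{x_n\le CaR^{1+\beta}\},\qquad G\cap Q_R\subset\{x_n\ge-CaR^{1+\beta}\}.
\end{equation}

\textit{Step 1. The averaged height.} Let $\varrho(x',t)=(1+|x'|+|t|^{1/\sigma})^{1+\beta}$ and $R_k=a^{-1/4}$. Take a continuous cutoff $0\le\zeta(x',t)\le1$, equal to $1$ for $|x'|,|t|\le R_k/2$ and supported in $\{|x'|,|t|\le R_k\}$. On its support, $a\varrho\le Ca^{1/2}$. For $t\le0$ define
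$$v_k(x',t)=\frac{\zeta(x',t)}a\int_{-1}^1\big(\chi_{F_t}(x',x_n)-\chi_{\{x_n<0\}}\big)\,dx_n.$$
By \eqref{eq:growth}, $|v_k|\le C\varrho$. Since $F$ is closed, $v_k$ is upper semicontinuous.

\textit{Step 2. A linear problem.} On $\R^{n-1}$ let $J(z)=2|z|^{-n-s}$, which is a kernel of order $\sigma$. Take a smooth radial function $0\le\eta\le1$, with $\eta=0$ in $B_{1/2}$ and $\eta=1$ outside $B_1$. Set $J_1=(1-\eta)J$, $J_2=\eta J$, $N=\int J_2$, and
$$\mathcal A\phi(x')=\PV\int\big(\phi(x')-\phi(x'+z)\big)J_1(z)\,dz+N\phi(x').$$
The semigroup generated by $-\mathcal A$ is the convolution with $e^{-Nt}\pi_t$, where $\pi_t$ is a probability measure with second moment $Ct$. For $|v|\le C\varrho$, the function
$$W[v](\cdot,t)=\int_{-\infty}^te^{-N(t-\tau)}\,\pi_{t-\tau}*J_2*v(\cdot,\tau)\,d\tau$$
solves $(\p_t+\mathcal A)W[v]=J_2*v$. Since $1+\beta<\sigma$, we have
\begin{equation}\label{eq:W}
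|\p_tW[v]|+|D^i_{x'}W[v]|\le C_i\varrho\qquad\text{for all }i\geq0.
\end{equation}
If $v$ is continuous, $W[v]$ is $C^1$ in time. Put $w_k=W[v_k]$. We also fix $\Theta=C_1+|x'|^2+t^2$, with $C_1$ so large that $(\p_t+\mathcal A)\Theta\geq1$.

\textit{Step 3. Linearization.} Let $(x',t)$ lie in a fixed bounded set. Let $\phi$ have its first time derivative, and its space derivatives up to order two, bounded independently of $k$ on bounded sets. Assume that $x=(x',a\phi(x',t))\in F_t$, and that $F\subset\{y_n\le a\phi\}$ for $|y'-x'|\le1$, $|y_n|\le1$ and times in $(t-1,t]$. We claim that
\begin{equation}\label{eq:lin}
\phi_t+\mathcal A\phi-J_2*v_k\le o(1)\quad\text{at }(x',t),\ \text{as }k\to\infty.
\end{equation}

We have
$$H[F_t](x)=2\PV\int\big(\chi_{\{y_n<x_n\}}-\chi_{F_t}\big)(y)\,K(y-x)\,dy.$$
By \eqref{eq:growth}, within $B_R$ the integrand is supported in $\{|y_n|\le CaR^{1+\beta}\}$, for $1\le R\le2^k$. We sum over dyadic annuli. The region outside $\{|y'|<R_k/2,\ |y_n|<1\}$ then contributes, in absolute value, at most
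$$C\big(aR_k^{\beta-s}+2^{-ks}\big)=o(a).$$
We split what remains with the weights $1-\eta(y'-x')$ and $\eta(y'-x')$.

In the first part we replace $F_t$ by the subgraph of $a\phi$. This gives the lower bound
$$2\PV\int(1-\eta(z))\,|z|^{1-n-s}\,\mathsf g\Big(a\,\frac{\phi(x',t)-\phi(x'+z,t)}{|z|}\Big)dz,$$
where $\mathsf g(\xi)=\int_0^\xi(1+\tau^2)^{-\frac{n+s}2}d\tau$. The function $\mathsf g(\xi)-\xi$ is odd and has derivative $O(\xi^2)$. Pairing $z$ with $-z$, the integral equals $a(\mathcal A\phi-N\phi)+O(a^3)$.

In the second part, the integrand is supported where $|y'-x'|\geq\frac12$ and $|y_n-x_n|\le Ca^{1/2}$. There $K(y-x)=(1+O(a))|y'-x'|^{-n-s}$. Integrating in $y_n$, this part equals $a(N\phi-J_2*v_k)+o(a)$.

Thus $H[F_t](x)\ge a(\mathcal A\phi-J_2*v_k)-o(a)$. Applying (V1) to $a\phi-y_n$ gives \eqref{eq:lin}.

\textit{Step 4. Trapping.} Fix $\eps>0$. Since $\varrho=o(\Theta)$ at infinity, we can choose $\Lambda\geq1/\eps$ such that $\eps\Theta$ exceeds any prescribed multiple of $\varrho$ when $\max\{|x'|,|t|\}\geq\Lambda-2$. Let
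$$\mathcal R=\{|x'|\le\Lambda,\ |x_n|\le1,\ -\Lambda\le t\le0\}.$$
We claim that, for large $k$,
\begin{equation}\label{eq:trap}
F\cap\mathcal R\subset\{x_n\le a(w_k+\eps\Theta)\},\qquad G\cap\mathcal R\subset\{x_n\ge a(w_k-\eps\Theta)\}.
\end{equation}

Let $\tilde v\geq v_k$ be continuous, with $|\tilde v|\le C\varrho$, and let
$$m=\max_{F\cap\mathcal R}\big(x_n/a-W[\tilde v]-\eps\Theta\big).$$
Suppose that $m>0$. By \eqref{eq:growth} and \eqref{eq:W}, $m$ is bounded independently of $k$, and it is attained where $|x'|,|t|<\Lambda-2$. So Step 3 applies to $\phi=W[\tilde v]+\eps\Theta+m$. However,
$$\phi_t+\mathcal A\phi-J_2*v_k\ge J_2*(\tilde v-v_k)+\eps+Nm\geq\eps,$$
which contradicts \eqref{eq:lin} for large $k$, independently of $\tilde v$. Hence $m\le0$. Since $v_k$ is upper semicontinuous, we may let $\tilde v$ decrease to $v_k$, and we obtain the first inclusion.

The same argument applies to $G$, after a reflection. It involves the averaged height of the complement of $G$. This equals $v_k$ almost everywhere because $|M|=0$, so it produces the same function $w_k$.

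\textit{Step 5. Conclusion.} By \eqref{eq:W}, a subsequence of $w_k$ converges locally uniformly, with its spatial derivatives, to some $w$ with $|w|\le C\varrho$. By \eqref{eq:trap}, $v_k\to w$ locally uniformly as well, and $w(0,0)=0$. Therefore $(\p_t+\mathcal A)w=J_2*w$, that is,
$$w_t+c\,(-\Delta)^{\sigma/2}w=0\quad\text{in }\R^{n-1}\times(-\infty,0),$$
with $c>0$. The Liouville theorem \cite[Theorem 2.1]{FR17} states that a solution bounded by $CR^\gamma$ in $Q_R$ for all $R\geq1$, with $\gamma<\sigma$, is a polynomial in $x'$ of degree at most $\lfloor\gamma\rfloor$. Here $\gamma=1+\beta$. So $w$ is affine in $x'$, and the equation gives $w=p\cdot x'$.

By \eqref{eq:trap}, in $Q_{1/2}$ we have $x_n-ap\cdot x'\le o(a)$ on $F$ and $x_n-ap\cdot x'\geq-o(a)$ on $G$. Thus \eqref{eq:flatj} holds for $j=k+1$ when $k$ is large, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
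Let $(x,t)\in M\cap Q_{3/4}$, and rescale $Q_{1/8}(x,t)$ to $Q_1$. If $\eps_0$ is small, \eqref{eq:flatj} holds for $j\le k_0$ with $\nu_j=e_n$. By Proposition \ref{prop:improve} it holds for all $j$. By \eqref{eq:nu}, $\nu_j$ converges to some $\nu$, and $|\nu-e_n|\le C2^{-k_0\beta}\le\frac14$ after enlarging $k_0$. Moreover,
$$|(y-x)\cdot\nu|\le Cr^{1+\beta}\quad\text{for all }(y,\tau)\in M\cap Q_r(x,t),\ r\le\tfrac18.$$
Since $M\cap Q_1\subset\{|x_n|\le\eps_0\}$, this prevents two points of $M\cap Q_{3/4}$ from lying on one vertical line at the same time, if $\eps_0$ is small. Each vertical segment crossing the slab contains a zero of $u$. Hence $M\cap Q_{1/2}$ is a graph, and the last inequality gives \eqref{eq:C1b}.
\end{proof}

\section{Decay at singular points}\label{sec:decay}

We say that $A\subset\R^n$ is \emph{$(\delta,R)$-flat} if $|(A\triangle P)\cap B_R|\le\delta$ for some half-space $P$. The half-space is allowed to contain $B_R$ or to miss it.

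First we show that this weak flatness, on a fixed fraction of the times, already forces regularity.

\begin{prop}\label{prop:times}
Given $T\in(0,\frac12]$, there are $R\geq4$ and $\delta>0$ with the following property. Let $u$ be a solution for $t>-1$, with $|M|=0$ and $(0,0)\in M$. If $G_t$ is $(\delta,R)$-flat for a set of times $t\in(-T,-T/2)$ of measure at least $T/4$, then $(0,0)$ is a regular point.
\end{prop}

\begin{proof}
Let $\eps_0$ be given by Theorem \ref{thm:flat} with $\beta=s/2$. Put $r=(T/2)^{1/\sigma}$ and $\eps_1=\eps_0r/6$. Choose $\rho\geq1/\eps_1$ so large that a ball of radius at least $\rho/2$ shrinks by less than $\eps_1/2$ in unit time. Let $R=3\rho$.

Cover $\mathbb S^{n-1}\times[-R,R]$ by finitely many sets of diameter $\eps_1/(2R)$, and recall that $|M_t|=0$ for almost every $t$. By the pigeonhole principle there are a unit vector $e$, a number $c$, and a set of times $\mathcal T\subset(-T,-T/2)$ such that, for $t\in\mathcal T$,
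$$|G_t\cap B_R\cap\{z\cdot e>c+\eps_1\}|\le\delta,\qquad |F_t\cap B_R\cap\{z\cdot e<c-\eps_1\}|\le\delta.$$
Moreover $|\mathcal T|\ge\mu$, where $\mu>0$ does not depend on $\delta$.

Choose $\delta$ by Lemma \ref{lem:clear}, rescaled to balls of radius $\rho$. Together with (V2), it gives the following. If $B_\rho(z_0)\subset B_R\cap\{z\cdot e>c+\eps_1\}$, then $B_{\rho-\eps_1}(z_0)$ does not meet $G_t$ for any $t\in[-T/2,T]$. The symmetric statement holds for $F$.

If $c\le-3\eps_1$, taking $z_0=(\rho-2\eps_1)e$ contradicts $0\in G_0$. In the same way $c<3\eps_1$. We may therefore take $z_0=\pm(\rho+4\eps_1)e$. Since $\rho\eps_1\geq1$, we obtain
$$G_t\cap B_1\subset\{z\cdot e<6\eps_1\},\qquad F_t\cap B_1\subset\{z\cdot e>-6\eps_1\}$$
for $t\in[-T/2,T]$. Now apply Theorem \ref{thm:flat} in $Q_r(0,\tau)$, with $\tau>0$ small.
\end{proof}

The next lemma compares the curvatures of two closed sets at points where their weighted distance is attained. It assumes nothing on their perimeters.

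\begin{lem}\label{lem:move}
Let $\eps,d>0$ be small, depending on $n$ and $s$. Let $A,D\subset\R^n$ be closed, and let $x\in A$ and $y=x+de\in D$, with $|e|=1$. Let $h\in C^2(\R^n)$ satisfy $0<h\le4$, $h(x)=1$ and $|\nabla h|+|D^2h|\le\eps$. Assume that $H[A](x)<\infty$ and
\begin{equation}\label{eq:sep}
|z-w|\geq d\,h(z)\quad\text{for all }z\in A,\ w\in D.
\end{equation}
Put $\gamma=|e+d\nabla h(x)|$. Then
\begin{equation}\label{eq:noloss}
H[D](y)+\gamma^{-s}H[A](x)\geq-C\eps d,
\end{equation}
with $C=C(n,s)$. If in addition $x\in B_2$ and $A$ is not $(\delta,R)$-flat, with $R\ge4$, then
\begin{equation}\label{eq:gain}
H[D](y)+\gamma^{-s}H[A](x)\geq c\,d,
\end{equation}
provided that $\eps$ and $d$ are small enough. This smallness and $c>0$ depend only on $n$, $s$, $\delta$ and $R$.
\end{lem}

\begin{proof}
By \eqref{eq:sep}, $A$ and $D$ have exterior tangent balls at $x$ and $y$, so both curvatures are defined.

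Let $q=\nabla h(x)$. Choose a rotation $O$ with $\gamma O^{\mathsf T}e=e+dq$ and $|O-I|\le C\eps d$. Define the matrix $S$ by
$$Sz=d^{-1}(\gamma O-I)z-(q\cdot z)e.$$
Then $|S|\le C\eps$ and $S^{\mathsf T}e=0$, so $Sz\perp e$ for all $z$. Take $\eta\in C_c^\infty(B_1)$ equal to $1$ near the origin, and set
$$\xi(x+z)=h(x+z)\Big(1-\frac{\eps|z|^2}{1+|z|^2}\Big)\frac{e+\eta(z)Sz}{|e+\eta(z)Sz|},\qquad\Psi=\mathrm{id}+d\,\xi.$$
We have $|D\xi|+|D^2\xi|\le C\eps$, so $\Psi$ is a diffeomorphism of $\R^n$. By construction,
$$\Psi(x)=y,\qquad D\Psi(x)=\gamma O.$$
Since $|\xi|<h$ away from $x$, \eqref{eq:sep} gives $\Psi(A)\cap D=\{y\}$. Therefore
\begin{equation}\label{eq:split}
H[D](y)=\mathcal I+\PV\int(2\chi_{\Psi(A)}-1)K(w-y)\,dw,
\end{equation}
where
$$\mathcal I=2\int_{D^c\setminus\Psi(A)}K(w-y)\,dw\geq0.$$

We change variables $w=\Psi(x+z)$ in the principal value. The excised region differs from a ball of radius $\rho$ around $x$ by a shell of width $O(\rho^2)$. This contributes $O(\rho^{1-s})$, which vanishes in the limit. Because $D\Psi(x)$ is a similarity,
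$$\big|K(\Psi(x+z)-y)\det D\Psi(x+z)-\gamma^{-s}K(z)\big|\le C\eps d\min\{|z|,1\}K(z).$$
The right-hand side is integrable, since $s<1$. So the principal value in \eqref{eq:split} equals $-\gamma^{-s}H[A](x)+O(\eps d)$, and \eqref{eq:noloss} follows.

For \eqref{eq:gain} we must bound $\mathcal I$ from below. Let $d'=(1-8R\eps)d$. By \eqref{eq:sep}, $(A+\overline{B_{d'}})\cap B_{3R}\subset D^c$. Take $\varphi\in C_c^\infty(B_{3R})$, with $0\le\varphi\le1$ and $\varphi=1$ in $B_{2R}$. Since $K(\cdot-y)\geq c_R$ in $B_{3R}$,
\begin{align*}
\mathcal I&\geq c_R\int(\chi_{D^c}-\chi_{\Psi(A)})\varphi\\
&\geq c_R\int\big(\chi_{A+\overline{B_{d'}}}-\chi_{A+d'e}\big)\varphi-c_R\Big|\int_A\big(\varphi(\Psi(z))\det D\Psi(z)-\varphi(z+d'e)\big)dz\Big|.
\end{align*}
The first integral is at least $cd'$ by Lemma \ref{lem:half}. The second is at most $C_R\eps d$ in absolute value. This proves \eqref{eq:gain} for small $\eps$.
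\end{proof}

With these two tools we can lower the slope of $u$ near a singular point.

\begin{prop}\label{prop:slope}
There are $\eps,\theta\in(0,\frac12)$, depending only on $n$ and $s$, with the following property. Let $u$ be a solution for $t>-1$, with $|u_t|\le1$ and $|M|=0$, and let $(0,0)\in M$ be a singular point. Let $\omega(x)=(1+|x|^2)^{\eps/2}$, and assume that
\begin{equation}\label{eq:hyp}
u(y,t)\le\omega(x)|y-x|\quad\text{for }(x,t)\in G,\ t\in(-1,0],\ |y-x|\le1.
\end{equation}
Then
$$u(y,t)\le(1-\eps/4)|y-x|\quad\text{for }(x,t)\in G\cap Q_\theta,\ |y-x|\le\theta.$$
\end{prop}

\begin{proof}
The constants are chosen in this order. First comes $C_0=C_0(n,s)\geq1$, fixed in Step 3, and we put $T=1/(4C_0)$. Then $R$ and $\delta$ are given by Proposition \ref{prop:times}. Finally $\eps$ is small, and $\theta$ is smaller still, with $\theta^\sigma\le T/2$. Constants denoted by $C$ depend only on $n$ and $s$, and not on $C_0$.

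\textit{Step 1. The barrier.} Let $\mathcal N$ be the set of $t\in(-T,-T/2)$ for which $G_t$ is not $(\delta,R)$-flat. By Proposition \ref{prop:times}, $|\mathcal N|\geq T/4$. The map $t\mapsto\chi_{G_t}\in L^1(B_R)$ is continuous at every $t$ with $|M_t|=0$. So almost every point of $\mathcal N$ is an interior point, and there is a smooth function $g$ supported in $\mathcal N$ with $0\le g\le8/T$ and $\int g=1$. Define
$$m(t)=\eps\int_{-T}^tg-C_0\eps(t+T),\qquad t\in[-T,0].$$
Then $m(-T)=0$ and $|m|\le\eps$. Also $m\geq3\eps/4$ in $[-T/2,0]$.

Take a smooth $0\le\zeta\le1$, with $\zeta=0$ in $B_1$ and $\zeta=1$ outside $B_2$. Set
$$\psi(x,t)=\omega(x)\big(1+\eps\zeta(x)-m(t)\big),\qquad\tilde u=\min\{u,2\theta\},$$
and
$$\Phi(x,y,t)=\tilde u(y,t)-\psi(x,t)|y-x|.$$
We claim that $\Phi\le0$ whenever $(x,t)\in G$ and $t\in[-T,0)$. By (V2) the same then holds at $t=0$. This proves the proposition, because in $Q_\theta$ we have $\psi\le(1+\eps/2)(1-3\eps/4)\le1-\eps/4$.

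Note that $\psi\geq\frac12$, and that $\psi\geq\omega$ if $|x|\geq2$ or $t=-T$. Also, $\tilde u$ satisfies \eqref{eq:hyp} for all $y$. Hence, for $(x,t)\in G$,
\begin{equation}\label{eq:where}
\Phi(x,y,t)>0\quad\Longrightarrow\quad|x|<2,\quad t>-T,\quad0<|y-x|<4\theta.
\end{equation}

\textit{Step 2. The contact point.} Suppose that the claim fails. For $\kappa>0$ small and $j$ large, consider
$$\Phi_j=\tilde u(y,t')-\psi(x,t)|y-x|-\frac j2(t-t')^2-\frac\kappa{|t|}$$
on the set where $(x,t)\in G$, $t\in[-T,0)$, $y\in\R^n$ and $t'\in[-\frac12,0]$. Once $\kappa$ is fixed, $\sup\Phi_j$ is bounded below by a positive constant independent of $j$. Since $|\tilde u_t|\le1$, we have $\Phi_j\le\Phi(x,y,t)+\frac1{2j}$.

So, for large $j$, the supremum is attained at a point $(x,y,t,t')$ satisfying the conclusions of \eqref{eq:where}. There $|t|\geq\kappa$ and $|t-t'|\le2/j$, so $t'$ is an interior point. Maximality in $t'$ shows that $b=j(t'-t)$ satisfies $|b|\le1$.

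Write $y-x=de$ with $|e|=1$, and let $\ell=\tilde u(y,t')>0$. Put
$$A=G_t,\qquad D=\{u(\cdot,t')\geq\ell\},\qquad h=\frac{\psi(x,t)}{\psi(\cdot,t)}.$$
Maximality in $(x,y)$ gives \eqref{eq:sep}. Moreover $0<h\le4$ and $|\nabla h|+|D^2h|\le C\eps$. Let $\gamma=|e+d\nabla h(x)|$, $H_1=H[D](y)$ and $H_2=H[A](x)$.

Up to additive constants, maximality provides the test functions
$$\psi(x,t)|w-x|+\frac j2(t-\tau)^2\qquad\text{and}\qquad\psi(z,\tau)|y-z|+\frac j2(\tau-t')^2+\frac\kappa{|\tau|}.$$
The first is a function of $(w,\tau)$, admissible in (V1) for $\{u\geq\ell\}$ at $(y,t')$. The second is a function of $(z,\tau)$, admissible for $G$ at $(x,t)$. Its spatial gradient there is $-\psi\,(e+d\nabla h(x))$, and its last term is increasing in $\tau$. Thus, with $\psi$ and $\psi_t$ evaluated at $(x,t)$,
\begin{equation}\label{eq:visc}
b+\psi H_1\le0,\qquad d\psi_t-b+\psi\gamma H_2\le0.
\end{equation}

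\textit{Step 3. The contradiction.} For small $\eps$ we have $d|\psi_t|\le1$. So \eqref{eq:visc} gives $H_1,H_2\le C$, and then \eqref{eq:noloss} gives $|H_2|\le C$. Since $|\gamma-1|\le C\eps d$, we get $|\gamma-\gamma^{-s}||H_2|\le C\eps d$. Adding the two inequalities in \eqref{eq:visc}, we obtain
\begin{equation}\label{eq:final}
H_1+\gamma^{-s}H_2\le\frac{d\,m'(t)}{1+\eps\zeta(x)-m(t)}+C\eps d.
\end{equation}

If $g(t)=0$, then $m'(t)=-C_0\eps$, and the right-hand side is at most $(C-C_0/2)\eps d$. This contradicts \eqref{eq:noloss} if $C_0$ is large, and we fix $C_0$ in this way.

If $g(t)>0$, then $A$ is not $(\delta,R)$-flat. By \eqref{eq:gain} and \eqref{eq:final}, $c\,d\le(16/T+C)\eps d$. This is false for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Translate, rescale, and multiply $u-\lambda$ by a constant. We may then assume that the singular point is $(0,0)$, that $\lambda=0$, that $u$ is a solution for $t>-1$, and that $|\nabla u|,|u_t|\le1$. Choose $0<\alpha\le\min\{\eps,s\}$ with $\theta^{2\alpha}\geq1-\eps/4$. We show by induction that
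\begin{equation}\label{eq:ind}
u(y,t)\le\theta^{k\alpha}|y-x|\quad\text{for }(x,t)\in G\cap Q_{\theta^k},\ |y-x|\le\theta^k.
\end{equation}
For $k=0$ this holds, even with no restriction on $x$ and $y$. Assume it up to $k$, and let
$$u_k(x,t)=\theta^{-k-(k-1)\alpha}\,u(\theta^kx,\theta^{k\sigma}t).$$
Since $\alpha\le s$, we have $|\p_tu_k|\le\theta^{ks-(k-1)\alpha}\le1$. This is the point where the gap between the orders of $\p_t$ and $H$ is used.

Let us check \eqref{eq:hyp} for $u_k$. If $|x|<1$, \eqref{eq:ind} gives the slope $\theta^\alpha\le1$. If $\theta^{-(i-1)}\le|x|<\theta^{-i}$ with $1\le i\le k$, then \eqref{eq:ind} at step $k-i$ gives the slope $\theta^{-(i-1)\alpha}\le|x|^\alpha\le\omega(x)$. If $|x|\ge\theta^{-k}$, the global Lipschitz bound gives the same estimate.

Hence Proposition \ref{prop:slope} applies to $u_k$. It yields \eqref{eq:ind} at step $k+1$, because $(1-\eps/4)\theta^{(k-1)\alpha}\le\theta^{(k+1)\alpha}$.

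Taking $(x,t)=(0,0)$ in \eqref{eq:ind}, we get $u(y,0)\le C|y|^{1+\alpha}$. The same bound holds for $-u$. Together with $|u_t|\le1$, this is \eqref{eq:decay}.
\end{proof}

\section{Size of the singular set}\label{sec:size}

By Theorem \ref{thm:decay}, singular points are critical points of $u$, with a uniform rate. What remains is a covering argument of Sard type, as in \cite{FRS20,RT24}.

\begin{proof}[Proof of Theorem \ref{thm:size}]
By Proposition \ref{prop:lip}, $u$ is Lipschitz. We discard the countably many $\lambda$ with $|\{u=\lambda\}|>0$.

Fix a compact set $\mathcal K\subset\R^n\times(0,\infty)$. For small $r$, cover it by $Cr^{-n-\sigma}$ boxes $Q=Q'\times I$, where $Q'$ is a cube of side $r$ and $|I|=r^\sigma$. By \eqref{eq:decay}, the values $\lambda$ for which $\Sigma^\lambda$ meets a given box $Q$ lie in an interval $\Lambda_Q$ of length $Cr^{1+\alpha}$. Set
$$N_r(\lambda)=\sum_Q\chi_{\Lambda_Q}(\lambda),\qquad N_r(\lambda,t)=\sum_{Q=Q'\times I}\chi_{\Lambda_Q}(\lambda)\chi_I(t).$$
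Then $\Sigma^\lambda\cap\mathcal K$ is covered by $N_r(\lambda)$ boxes, and its slice at time $t$ is covered by $N_r(\lambda,t)$ cubes. Moreover,
$$\int r^{n+s-\alpha}N_r(\lambda)\,d\lambda\le C,\qquad\iint r^{n-1-\alpha}N_r(\lambda,t)\,d\lambda\,dt\le C.$$
By Fatou's lemma, the lower limits of the two integrands along $r=2^{-i}$ are finite almost everywhere. This gives both dimension bounds inside $\mathcal K$. We conclude by Fubini's theorem and an exhaustion by compact sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mc}]
By Proposition \ref{prop:arrival}, $u=(\Gamma-t)_+$ is a Lipschitz solution. For $\lambda>0$, its level set $\{\Gamma(x)=t+\lambda\}$ is a graph, so it has measure zero. It is also a time translate of the flow of $E_0$. Thus Theorem \ref{thm:decay} gives
\begin{equation}\label{eq:Gamma}
|\Gamma(x_0+x)-\Gamma(x_0)|\le C|x|^{1+\alpha}\quad\text{for all }x_0\in\Sigma_t,
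\end{equation}
with $C$ locally uniform in $t>0$.

Conversely, let $x_0\in\{\Gamma=t\}$ be regular, with normal $\nu$. For small $r>0$, the point $x_0+r\nu$ lies on the interface at time $\Gamma(x_0+r\nu)$. By \eqref{eq:C1b},
$$r\le C|\Gamma(x_0+r\nu)-\Gamma(x_0)|^{(1+\beta)/\sigma}$$
for every $\beta<s$. Choosing $\beta$ with $\sigma/(1+\beta)<1+\alpha$, we see that \eqref{eq:Gamma} fails at $x_0$.

Finally, cover $E_0$ by $Cr^{-n}$ cubes of side $r$, and let $t$ range over a compact subset of $(0,\infty)$. By \eqref{eq:Gamma}, the times at which $\Sigma_t$ meets a given cube lie in an interval of length $Cr^{1+\alpha}$. The dimension bound follows from Fatou's lemma, as before.
\end{proof}

\appendix

\section{Two lemmas on sets of small measure}\label{sec:app}

The first lemma says that a phase which is small in measure, at a positive fraction of the times, disappears.

\begin{lem}\label{lem:clear}
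Given $\mu,\eps\in(0,1)$, there is $\delta>0$ with the following property. Let $Z$ be a closed set satisfying (V1) and (V2). Let $\mathcal T$ be a set of times with $|\mathcal T|\geq\mu$, contained in an interval $[t_1,t_2]$ of length at most $1$. If $|Z_t\cap B_1|\le\delta$ for all $t\in\mathcal T$, then $Z_t\cap B_{1-\eps}=\emptyset$ for some $t\in[t_1,t_2]$.
\end{lem}

\begin{proof}
We find a small hole in $Z$ and make it grow through all scales.

\textit{Step 1. The starting point.} Let $f(t)=|\mathcal T\cap(t_1,t)|-\frac\mu2(t-t_1)$, so that $f(t_1)=0$ and $f(t_2)\geq\mu/2$. Let $\mathcal S$ be the set of $t$ such that $f\ge f(t)$ in $[t,t_2]$. Then $f(\mathcal S)\supset(0,\mu/2)$. Almost everywhere in $\mathcal S$ we have $0\le f'\le1$, and hence $t\in\mathcal T$. So $|\mathcal S\cap\mathcal T|\geq\mu/2$.

Therefore the set $\mathcal T'=\mathcal S\cap\mathcal T\cap[t_1,t_2-\mu/4]$ has measure at least $\mu/4$, and each $t_0\in\mathcal T'$ satisfies
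\begin{equation}\label{eq:sun}
|\mathcal T\cap(t_0,t_0+\tau)|\geq\mu\tau/2\quad\text{for }0<\tau\le\mu/4.
\end{equation}
Let $Y=Z\cap(B_1\times\mathcal T)$, so that $|Y|\le\delta$. We use the weak type inequality for the parabolic maximal function. If $\delta$ is small, it gives a point $(x_0,t_0)\in(B_{\eps/4}\times\mathcal T')\setminus Z$ with
\begin{equation}\label{eq:max}
\big|Y\cap\big(B_r(x_0)\times(t_0,t_0+r^\sigma)\big)\big|\le\delta^{1/2}r^{n+\sigma}\quad\text{for all }r>0.
\end{equation}

\textit{Step 2. Growth of the hole.} Let $\vartheta^\sigma=\mu/4$, and fix $\kappa\le\mu/4$ with
$$2c_0(2/\vartheta)^s\kappa\le\min\{\vartheta/2,\ \eps/4\}.$$
We claim that
\begin{equation}\label{eq:hole}
\overline{B_r}(x_0)\cap Z_{t_0+\kappa r^\sigma}=\emptyset\quad\text{for all }r\le1-3\eps/4.
\end{equation}
This proves the lemma. Since $Z$ is closed, \eqref{eq:hole} holds for small $r$. So it is enough to deduce it for $r$ from its validity for $\vartheta r$.

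Let $I=(t_0+\kappa(\vartheta r)^\sigma,\ t_0+\kappa r^\sigma)$. By \eqref{eq:sun}, $|\mathcal T\cap I|\geq\mu\kappa r^\sigma/4$. The set
$$I'=\{t\in I:|Z_t\cap B_{2r}(x_0)\cap B_1|<\delta^{1/4}r^n\}$$
is open, because $Z$ is closed. By \eqref{eq:max} and Chebyshev's inequality, $|I'|\geq\mu\kappa r^\sigma/8$ if $\delta$ is small. Take $g\in C_c^\infty(I')$ with $\int g=1$ and $0\le g\le16/(\mu\kappa r^\sigma)$.

Let $b=2c_0(\vartheta r/2)^{-s}$. Define $R(t)$ on $\overline I$, with initial value $\vartheta r$, by
$$R'=\big((1-\vartheta)r+b|I|\big)g-b.$$
Its final value is $r$. By the choice of $\kappa$, we have $\vartheta r/2\le R\le(1+\eps/4)r$ and $R'\le32r^{-s}/(\mu\kappa)$.

Suppose that $\overline{B_{R(t)}}(x_0)$ meets $Z_t$ for a first time $t$. By (V2) it does so at a point $x$ of its boundary, and (V1) gives $H[Z_t](x)\le R'(t)$.

If $t\notin I'$, then $R'=-b<-c_0R^{-s}\le H[Z_t](x)$, a contradiction.

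If $t\in I'$, note that $B_{\eps r/4}(x)\subset B_{2r}(x_0)\cap B_1$. For small $\eta>0$, we split \eqref{eq:H} at the radii $\eta r$ and $\eps r/4$, and we use the exterior ball in the innermost region. This gives
$$r^sH[Z_t](x)\geq c\,\eta^{-s}-C\vartheta^{-1}\eta^{1-s}-2\delta^{1/4}\eta^{-n-s}-C\eps^{-s}.$$
Choosing first $\eta$ and then $\delta$ small, the right-hand side exceeds $32/(\mu\kappa)$. This is again a contradiction, and \eqref{eq:hole} follows.
\end{proof}

The second lemma says that only for half-spaces does one translate almost fill a whole tubular neighbourhood.

\begin{lem}\label{lem:half}
Given $R\geq4$ and $\delta>0$, there are $c,d_0>0$ with the following property. If $A$ is closed and not $(\delta,R)$-flat, then
$$\big|\big((A+\overline{B_d})\setminus(A+de)\big)\cap B_{2R}\big|\geq c\,d$$
for all $d\le d_0$ and all unit vectors $e$.
\end{lem}

\begin{proof}
Otherwise there are sets $A_j$ which are not $(\delta,R)$-flat, numbers $d_j\to0$, and unit vectors $e_j\to e$, for which this measure is at most $d_j/j$. Let $f_j=\chi_{A_j}$. For $|e'|\le1$ and $\xi=d_j(e'-e_j)$ we have
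\begin{equation}\label{eq:oneside}
\int_{B_{2R-1}}\big(f_j(\cdot-\xi)-f_j\big)_+\le d_j/j.
\end{equation}
For a fixed smooth cutoff $\varphi$, we also have $|\int(f_j(\cdot-\xi)-f_j)\varphi|\le Cd_j$. Together, these give
$$\|f_j(\cdot-\xi)-f_j\|_{L^1(B_{R+2})}\le Cd_j.$$
Every vector of length at most $d_j$ is the difference of two such vectors $\xi$. Adding up small translations, we obtain
$$\|f_j(\cdot-\xi)-f_j\|_{L^1(B_{R+1})}\le C(|\xi|+d_j)\quad\text{for all }|\xi|\le\tfrac12.$$
Hence a subsequence of $f_j$ converges in $L^1(B_R)$ to some $\chi_{A_\infty}$.

Now test \eqref{eq:oneside} with $0\le\varphi\in C_c^\infty(B_R)$, divide by $d_j$, and pass to the limit. We find
$$\int_{A_\infty}(e'-e)\cdot\nabla\varphi\le0\quad\text{for all }|e'|\le1.$$
Thus $\chi_{A_\infty}$ is nondecreasing in $B_R$ along every direction $\xi$ with $\xi\cdot e<0$. So $A_\infty$ agrees with a half-space in $B_R$, and $A_j$ is $(\delta,R)$-flat for large $j$. This is a contradiction.
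\end{proof}

\end{document}
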